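# Tight Sample Complexity of Multistage Stochastic Convex Optimization via Nested Inexact Augmented Lagrangian Methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many conditional samples are needed to solve a $T$-stage stochastic convex program to accuracy $\varepsilon$, when the bound may not depend on the dimension. For fixed $T$, the answer is $\Theta(\varepsilon^{-2(T-1)})$ for Lipschitz value functions and $\Theta(\varepsilon^{-T})$ for smooth ones. With strongly convex stage costs, it is $\Theta(\varepsilon^{-(T-1)})$ and $\tilde\Theta(\varepsilon^{-1})$, respectively. Hölder smoothness interpolates between these cases. The upper bounds come from nesting randomly truncated inexact augmented Lagrangian methods, each of which passes a lower model to the stage above. The lower bounds hold for all randomized methods. They show that no method has sample complexity polynomial in $T$ and $1/\varepsilon$.

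## 1 Introduction

We study the multistage stochastic convex optimization problem

$$\phi_*:=\min_y\{\phi(y):=f_o(y)+Q_o(y)\},\tag{1}$$

whose data are indexed by a scenario tree with $T\ge2$ stages. A node of stage $t$ is a history $v=(\xi_2,\dots,\xi_t)$ of a random process that the decisions do not affect. The root $o$ has stage 1. Every other node has a convex cost $f_v(u,y)$, where $u$ is the previous decision and $y$ is the current one. The value functions are

$$V_v(u):=\min_y\{f_v(u,y)+Q_v(y)\},\qquad Q_v(y):=\mathbb E[V_{v'}(y)\mid v],\tag{2}$$

where $v'$ is a random child of $v$, and $Q_v\equiv0$ at stage $T$. The costs may take the value $+\infty$, so they can encode constraints.

A method knows $f_o$ and learns about the process by conditional sampling. To draw one *sample*, it names a node generated earlier and receives an independent child of that node, together with the child's entire cost function. A random point $y$ is an *$\varepsilon$-solution* if $\mathbb E\phi(y)-\phi_*\le\varepsilon$. The *sample complexity* of a problem class is the smallest worst-case expected number of samples with which a method finds an $\varepsilon$-solution.

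**Literature Review.** Shapiro and Nemirovski [19, 20] estimated that sample average approximation needs on the order of $\varepsilon^{-2(T-1)}$ scenarios. They argued from this that multistage problems are intractable in general. Their estimate concerns one method, as does the lower bound of Reaiche [14].

Lan and Zhou [12] introduced dynamic stochastic approximation, which passes approximate subgradients of the value functions between stages. It needs $O(\varepsilon^{-2(T-1)})$ samples, and $O(\varepsilon^{-(T-1)})$ under strong convexity, with no explicit dependence on the dimension. This is the closest earlier work. We know of no proof that these exponents are necessary for all methods, and of no smaller exponents for smooth problems with a general number of stages.

Other approaches move the exponential cost elsewhere. Bounds for dual dynamic programming assume stagewise independence and are exponential in the dimension [11, 24]. Mirror descent over policies [23] is exponential in $1/\varepsilon$. The hardness results of [6] concern very high accuracy, and those of [9] concern decisions that steer the process.

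There is also reason to suspect that the exponent need not grow with $T$. Multilevel Monte Carlo [5, 15] removes this growth for nested expectations [22] and nested compositional objectives [17]. It also reduces the bias of inexact inner solves in two-level optimization [1, 7, 8]. These results do not cover a high-dimensional minimization at each of $T$ levels. The question is therefore whether the exponent for (1) must grow with $T$, and at what rate.

Our algorithm builds on the analysis of the augmented Lagrangian method (ALM) by Burns and Liang [3], in the inexact proximal point tradition of [16, 21]. Their lower oracle approximation (LOrA) framework measures the error of an ALM step by the ordinary Lagrangian gap at the *updated* multiplier. They consider deterministic single-stage problems. For (2), their criterion says that the new multiplier is the slope of an approximate lower model of $V_v$, which is the information the preceding stage needs.

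**Contributions.** We answer the question for all the classes in Table 1.

First, we give a nested ALM (Theorem 2.1). We show that the criterion of [3], imposed only in expectation, makes the multipliers contract and also keeps the lower model accurate. The multiplier iteration can then be stopped at a random time. Under smoothness, this lowers the exponent from $2(T-1)$ to $T$, and from $T-1$ to $1$ in the strongly convex case.

Second, we prove matching lower bounds (Theorem 3.1) by a separate construction, which embeds Shamir's secret sharing [18] in the scenario tree. This proves the exponential growth anticipated in [20] for the conditional sampling model. It also shows that the exponents of [12] are optimal for nonsmooth problems.

**Organization.** Sections 2 and 3 state the upper and lower bounds. Section 4 isolates the multiplier iteration as a general framework. Section 5 proves the two main theorems, and Section 6 lists what remains open. The appendices analyze the framework and the inner loop.

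| Stage costs | Value functions | Upper bound from [12] | This work |
|---|---|---|---|
| convex | Lipschitz | $O(\varepsilon^{-2(T-1)})$ | $\Theta(\varepsilon^{-2(T-1)})$ |
| convex | smooth | $O(\varepsilon^{-2(T-1)})$ | $\Theta(\varepsilon^{-T})$ |
| strongly convex | Lipschitz | $O(\varepsilon^{-(T-1)})$ | $\Theta(\varepsilon^{-(T-1)})$ |
| strongly convex | smooth | $O(\varepsilon^{-(T-1)})$ | $\tilde\Theta(\varepsilon^{-1})$ |

*Table 1: Dimension-free sample complexity for fixed $T$. The method of [12] is stated for conic linking constraints and does not exploit smoothness. The tilde hides a factor $\log^{2(T-2)}(1/\varepsilon)$ in the upper bound.*

### 1.1 Basic Definitions and Notation

Unless marked otherwise, norms are Euclidean. We write $\partial V$ for the subdifferential and $\iota_X$ for the indicator function of $X$. All random objects are assumed measurable, and the expectations in (2) are assumed finite.

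The problem class has parameters $\mu\in[0,1]$, $\nu\in[0,1]$ and $L\ge1$. For $\delta\in(0,1]$, let $r(\delta)^2:=\min\{1,\delta/\mu\}$, with $r\equiv1$ if $\mu=0$. Define

$$A(\delta):=\frac{r(\delta)^2}{\delta^2},\qquad B(\delta):=r(\delta)^2\Big(\frac L\delta\Big)^{\frac2{1+\nu}},\qquad M(\delta):=\frac{L^{\frac2{1+\nu}}}{\delta^{\frac{1-\nu}{1+\nu}}},\qquad w(\delta):=\delta M(\delta).$$

Put $b:=2/(1+\nu)$ if $\mu=0$, and $b:=(1-\nu)/(1+\nu)$ otherwise. The definitions give $A,B\ge1$ and $wA=B$. They also give, for $\theta\ge1$,

$$\begin{gathered}A(2\delta)\le A(\delta)/2,\qquad B(2\delta)\le2^{-b}B(\delta),\qquad w(2\delta)\le2w(\delta),\\ A(\delta/\theta)\le\theta^2A(\delta),\qquad B(\delta/\theta)\le\theta^2B(\delta).\end{gathered}\tag{3}$$

Finally, let $\kappa:=1+2/T$, so that $\kappa^{2T}\le e^4$.

## 2 Upper Bound: Nested Augmented Lagrangian

Both of our bounds concern the following class.

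**Assumption 1.** For every node $v$ of stage $t\ge2$:

- (a) $f_v$ is proper and closed, and $f_v(u,y)-\frac\mu2\|y\|^2$ is jointly convex;
- (b) $f_v(u,y)<\infty$ implies $y\in X_t$, where $X_t$ is a known compact convex set of diameter at most 1;
- (c) $V_v$ is finite and 1-Lipschitz;
- (d) $V_v(x+h)\le V_v(x)+\langle g,h\rangle+L\|h\|^{1+\nu}$ for all $x$, $h$ and $g\in\partial V_v(x)$.

The root cost satisfies (a) and (b) without the variable $u$.

The unit constants are a normalization. For Lipschitz constant $G$ and diameter $D$, replace $(\varepsilon,L,\mu)$ by $(\varepsilon/(GD),\,LD^\nu/G,\,\mu D/G)$. Condition (d) with $(\nu,L)=(0,2)$ follows from (c), so that case assumes no smoothness. For $\nu>0$, condition (d) holds if each finite section $f_v(\cdot,y)$ has a $\nu$-Hölder gradient with constant $L$.

**Remark.** With hard linking constraints, one may know only that $V_v$ has a subgradient of norm at most 1 at each point of $X_{t-1}$. As in [24], replace $f_v$ by the closure of $\inf_{u'}\{f_v(u',y)+\|u-u'\|\}$. This enforces (c) and leaves $V_v$ unchanged on $X_{t-1}$.

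### 2.1 The Inner Proximal Loop

Stages communicate through the following object. A *stage-$t$ oracle with parameters $(\beta,\sigma,c)$*, where $\sigma,c\ge1$, takes a node $v$ of stage $t$ and a point $y$. It draws at most $c$ fresh samples in expectation and returns a random vector $g$ such that

$$\mathbb E\|g\|^2\le\sigma^2,\qquad Q_v(y')\ge Q_v(y)+\langle\mathbb Eg,y'-y\rangle-\beta\quad\text{for all }y'.\tag{4}$$

We call $\beta$ its *bias*.

To evaluate $V_v$ at $x$, we treat $u$ as a variable and dualize the constraint $u=x$. Algorithm 1 performs one inexact ALM step for this constraint.

> **Algorithm 1: $\mathrm{Inner}(v,x,\lambda,\rho,\delta)$ at a node of stage $t\le T-1$**
>
> **0.** Take a stage-$t$ oracle with parameters $(\delta/\kappa,\sigma,c)$. Set $\eta=\delta/T$ and $K=\lceil15\sigma^2A(\eta)\rceil$, and pick $y_0\in X_t$.
> If $\mu\le\eta$, set $\tau_k=2\sigma\sqrt K$ and $\omega_k=1/K$.
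> Otherwise, set $\tau_k=\mu(k+1)/2$ and $\omega_k=2(k+2)/(K(K+5))$.
>
> **1.** For $k=1,\dots,K$, obtain $g_k$ from the oracle at $(v,y_{k-1})$ and compute
> $$(u_k,y_k)=\arg\min_{u,y}\Big\{f_v(u,y)+\langle\lambda,x-u\rangle+\frac\rho2\|x-u\|^2+\langle g_k,y\rangle+\frac{\tau_k}2\|y-y_{k-1}\|^2\Big\}.$$
>
> **2.** Return $(\bar u,\bar y)=\sum_k\omega_k(u_k,y_k)$ and $\lambda^+=\lambda+\rho(x-\bar u)$.
>
> At the root, omit $u$ and all terms containing $x$, $\lambda$ or $\rho$.

### 2.2 The Nested Method

The stage-$(T-1)$ oracle samples one child $v'$ and returns a subgradient of $V_{v'}$ at the query point. It is valid for every bias, with $\sigma=c=1$.

The oracles of earlier stages are built recursively. Fix the target accuracy $\varepsilon\in(0,1]$ and define

$$S:=\sum_{0\le i\le6+\log_2(1/\varepsilon)}2^{-bi/2},\qquad\Lambda:=2^{24}T^3S^2,\qquad N_t(\delta):=2^{10}T^2A(\delta)\big(\Lambda B(\delta)\big)^{T-1-t}.$$

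> **Algorithm 2: Randomly truncated ALM (stage-$(t-1)$ oracle with bias $\beta$, for $2\le t\le T-1$)**
>
> *Input:* a node of stage $t-1$ and a point $x$.
>
> **0.** Set $J=1+\lfloor\log_2(\kappa/\beta)\rfloor$ and $\delta_l=2^{J-l}\beta/\kappa$ for $l=1,\dots,J$. Set
> $$\rho_l=8M(\delta_l)\quad(l<J),\qquad\rho_J=8TM(\delta_J).\tag{5}$$
> Let $p_1,\dots,p_J$ be probabilities proportional to $\sqrt{w(\delta_l)/N_t(\delta_l)}$.
>
> **1.** Sample a child $v$. Independently, draw an index $\ell$ with law $p$.
>
> **2.** Set $\lambda_0=0$. For $l=1,\dots,\ell$, let $\lambda_l$ be the multiplier returned by $\mathrm{Inner}(v,x,\lambda_{l-1},\rho_l,\delta_l)$.
>
> **3.** Return $(\lambda_\ell-\lambda_{\ell-1})/p_\ell$.
>
> The declared parameters are $\sigma^2=88T\sum_lw(\delta_l)/p_l$ and $c=3\sum_lp_lN_t(\delta_l)$.

Step 3 is the single-term estimator of Rhee and Glynn [15], applied to the ALM iterates. The complete method calls Algorithm 1 at the root with $\delta=\varepsilon$.

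**Theorem 2.1.** *Under Assumption 1, the point $\bar y$ returned at the root is an $\varepsilon$-solution of (1). The expected number of samples is at most*

$$2^{10}\,T^2A(\varepsilon)\,\big(2^{24}\,T^3S^2B(\varepsilon)\big)^{T-2}.$$

We have $S\le(1-2^{-b/2})^{-1}$ when $b>0$. In the remaining case, $\mu>0$ and $\nu=1$, we have $S\le7+\log_2(1/\varepsilon)$.

**Remark.** Each sample accounts for one proximal subproblem at its parent. A sample of stage $T$ also accounts for one subgradient computation. Thus the theorem also bounds the number of deterministic single-stage convex problems solved, up to a factor of two.

## 3 Lower Bound: Recursive Secret Sharing

The next theorem shows that the product $A(\varepsilon)B(\varepsilon)^{T-2}$ cannot be avoided.

**Theorem 3.1.** *Suppose that $512T^3\le B(\varepsilon)\le4A(\varepsilon)$. Consider any randomized method that finds an $\varepsilon$-solution of every instance satisfying Assumption 1. On some instance, whose decisions have dimension $O(A(\varepsilon)^2)$, its expected number of samples is at least*

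$$\frac{A(\varepsilon)}{2^{13}T^2}\left(\frac{B(\varepsilon)}{2^{13}T^4}\right)^{T-2}.$$

The restriction $B\le4A$ loses nothing. If it fails, apply Theorem 2.1 with $(\nu,L)=(0,2)$, and apply Theorem 3.1 with $L$ decreased until $B=4A$.

**Corollary 3.2.** *Fix $T$, $\nu$, $L$ and $\mu$. As $\varepsilon\to0$, the sample complexity under Assumption 1 is*

- *(a) $\Theta\big(\varepsilon^{-2-2(T-2)/(1+\nu)}\big)$ if $\mu=0$;*
- *(b) $\Theta\big(\varepsilon^{-1-(T-2)(1-\nu)/(1+\nu)}\big)$ if $\mu>0$ and $\nu<1$;*
- *(c) $\Omega(\varepsilon^{-1})$ and $O\big(\varepsilon^{-1}\log^{2(T-2)}(1/\varepsilon)\big)$ if $\mu>0$ and $\nu=1$.*

*Proof.* The upper bounds follow from Theorem 2.1. In (a) and (b), we may assume $L\le2$ when $\nu=0$. Then $B\to\infty$ and eventually $B\le4A$, so Theorem 3.1 applies. For (c), use Theorem 3.1 with two stages and $(\nu,L)=(0,2)$, and append trivial stages. The two-stage instances of Section 5.2 have affine value functions, so they satisfy Assumption 1(d) for all $\nu$ and $L$. ∎

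**Remark.** Take $\mu=\nu=0$, $L=2$ and $\varepsilon=1/(64T^2)$. Theorem 3.1 then gives at least $2^{T-1}$ samples, which rules out any bound polynomial in $T$ and $1/\varepsilon$. In case (c) with $\varepsilon\le\mu$, we have $B=L/\mu$. There the exponential growth remains, but its base is the condition number.

## 4 Framework for Multiplier Estimation

This section concerns a single convex function $V$ satisfying Assumption 1(c)–(d), and a fixed point $x$. The Lagrangian of $\min\{V(u):u=x\}$ is $\mathcal L(u,\lambda)=V(u)+\langle\lambda,x-u\rangle$.

> **Algorithm 3: Stochastic lower-model framework**
>
> *Input:* $\delta_1\in(1/2,1]$, $\delta_l=2^{1-l}\delta_1$, penalties as in (5), and $\lambda_0=0$.
>
> For $l=1,\dots,J$, find a random point $\bar u_l$ with finite second moment, and set
> $$\lambda_l=\lambda_{l-1}+\rho_l(x-\bar u_l),\qquad\Gamma_l(\cdot)=V(\bar u_l)+\langle\lambda_l,\cdot-\bar u_l\rangle.$$
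> The requirement, conditionally on the earlier iterations, is
> $$\mathbb E\,\Gamma_l(u')\le V(u')+\delta_l\quad\text{for every }u'.\tag{6}$$

Without the expectation, (6) reads $\mathcal L(\bar u_l,\lambda_l)-\min_u\mathcal L(u,\lambda_l)\le\delta_l$. This is the inequality through which [3] places the ALM in the LOrA framework. We need it only for comparison points $u'$ fixed before the step. The following theorem is proved in Appendix A.

**Theorem 4.1.** *The iterates of Algorithm 3 satisfy:*

- *(a) $\mathbb E\|\lambda_l-\lambda_{l-1}\|^2\le88T\,w(\delta_l)$ for $l=1,\dots,J$;*
- *(b) $V(x+h)\ge V(x)+\langle\mathbb E\lambda_J,h\rangle-\kappa\delta_J$ for every $h$.*

Part (a) controls the variance caused by truncation, and part (b) controls the bias. For $\nu=1$, a bound on the multiplier error alone would give a bias of order $\sqrt{\delta_J}$. The lower model gives order $\delta_J$, and this is what makes the exponents tight.

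## 5 Proofs of Main Complexity Results

### 5.1 Proof of Theorem 2.1

We first state the guarantee of the inner loop, which is proved in Appendix B.

**Lemma 5.1.** *Algorithm 1 draws at most $16T^2A(\delta)\sigma^2c$ samples in expectation. At a non-root node, $\bar u$ has a finite second moment and*

$$\mathbb E\big[V_v(\bar u)+\langle\lambda^+,u'-\bar u\rangle\big]\le V_v(u')+\delta\quad\text{for every }u'.$$

*At the root, $\mathbb E\phi(\bar y)\le\phi_*+\delta$.*

Suppose that the stage-$t$ oracles are valid, and condition on the sampled child $v$. By Lemma 5.1, Step 2 of Algorithm 2 consists of the first $\ell$ iterations of Algorithm 3, under the correspondence

$$\boxed{\;V=V_v,\qquad(\bar u_l,\lambda_l)=\text{the pair }(\bar u,\lambda^+)\text{ returned by }\mathrm{Inner}(v,x,\lambda_{l-1},\rho_l,\delta_l).\;}$$

The choice of $J$ ensures that $\delta_1\in(1/2,1]$.

**Proposition 5.2.** *For $1\le t\le T-1$ and $\beta\in[\varepsilon\kappa^{1-2t},1]$, the stage-$t$ oracle with bias $\beta$ is valid, and its parameters satisfy*

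$$\sigma^2c\le(\Lambda B(\beta))^{T-1-t}.$$

*Consequently, for $\delta\in[\varepsilon\kappa^{2-2t},1]$, Algorithm 1 at stage $t$ draws at most $N_t(\delta)$ samples in expectation.*

*Proof.* Write $m=T-1-t$. The first claim implies the second, because Lemma 5.1 and (3) bound the expected number of samples by

$$16T^2A(\delta)\big(\Lambda B(\delta/\kappa)\big)^m\le16e^4T^2A(\delta)\big(\Lambda B(\delta)\big)^m\le N_t(\delta).$$

The first claim holds at $t=T-1$. Assume it at some stage $t\ge2$, and consider Algorithm 2 with $\beta\in[\varepsilon\kappa^{3-2t},1]$. All its tolerances lie in $[\varepsilon\kappa^{2-2t},1]$, so the induction hypothesis applies to each inner call. They are also at least $\varepsilon e^{-4}$, so $J\le7+\log_2(1/\varepsilon)$. Abbreviate $w_l=w(\delta_l)$ and $n_l=N_t(\delta_l)$, and let $g$ be the output.

*Bias.* The index $\ell$ is independent of the iterates, so

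$$\mathbb E[g\mid v]=\sum_{l=1}^J\mathbb E[\lambda_l-\lambda_{l-1}\mid v]=\mathbb E[\lambda_J\mid v].$$

Average Theorem 4.1(b) over $v$. This gives the lower-model inequality in (4) with bias $\kappa\delta_J=\beta$.

*Second moment.* Theorem 4.1(a) gives $\mathbb E\|g\|^2\le88T\sum_lw_l/p_l=\sigma^2$. Moreover, $\sigma\ge1$ because $w_1\ge1/2$.

*Samples.* By (3), $n_{l-1}\le n_l/2$. Given $\ell=l$, the expected number of samples is therefore at most $1+\sum_{i\le l}n_i\le3n_l$. Averaging over $\ell$ gives the declared value of $c$.

*Product.* Since $wA=B$, we have $w_ln_l=2^{10}T^2\Lambda^mB(\delta_l)^{m+1}$. By (3), $w_ln_l\le2^{-b(J-l)}w_Jn_J$. The choice of $p$ now yields

$$\sigma^2c=264T\Big(\sum_l\sqrt{w_ln_l}\Big)^2\le264\cdot2^{10}\,T^3S^2\Lambda^mB(\beta/\kappa)^{m+1}\le\big(\Lambda B(\beta)\big)^{m+1}.$$

The last step uses $\kappa^{2(m+1)}\le e^4$ and $264\cdot2^{10}e^4<2^{24}$. This is the first claim at stage $t-1$. ∎

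**Proof of Theorem 2.1.** Apply Proposition 5.2 with $t=1$ and $\delta=\varepsilon$. The root oracle is valid, so Lemma 5.1 shows that $\bar y$ is an $\varepsilon$-solution. The expected number of samples is at most $N_1(\varepsilon)$, which is the stated bound. ∎

### 5.2 Proof of Theorem 3.1

Each node of the hard instance holds a hidden symbol, which it shares among its children by Shamir's scheme [18]. Composing such schemes along a tree is standard in cryptography [2]. Our task is to design convex costs under which a good first-stage decision must identify the symbol at the root.

**Parameters.** Write $A=A(\varepsilon)$ and $B=B(\varepsilon)$, and set

$$\Delta=4\varepsilon,\qquad R^2=\min\Big\{\frac14,\frac\varepsilon{\mu T}\Big\},\qquad a=8T\Big(\frac\varepsilon L\Big)^{\frac1{1+\nu}},$$

with $R^2=1/4$ if $\mu=0$. Let $a_t=a$ for $1\le t\le T-2$, and let $a_{T-1}=\Delta$. For $1\le t\le T-1$, define

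$$d_t=\Big\lfloor\frac{R^2}{2a_t^2}\Big\rfloor,\qquad k_t=\Big\lfloor\frac{d_t}{8T}\Big\rfloor.$$

The hypothesis $B\le4A$ gives $a\ge\Delta$. Since $R^2\ge r(\varepsilon)^2/(4T)$, the hypotheses also give

$$\frac{R^2}{2a^2}\ge\frac B{512T^3}\ge1,\qquad\frac{R^2}{2\Delta^2}\ge\frac A{128T}\ge1.$$

Hence

$$k_t+1\ge\frac B{2^{13}T^4}\quad(t\le T-2),\qquad k_{T-1}+1\ge\frac A{2^{11}T^2}.\tag{7}$$

Let $q$ be the smallest prime exceeding $\max\{8,d_1,\dots,d_{T-1}\}$. Each $d_t$ is at most $A$, so $q=O(A)$.

**The tree.** A node of stage $t\le T-1$ has $d_t$ equally likely children, labelled $1,\dots,d_t$. Draw the root symbol $s_o$ uniformly from $\mathbb F_q$. Given the symbol $s_v$ of a node of stage $t\le T-1$, draw a uniform polynomial $P_v$ over $\mathbb F_q$ with degree at most $k_t$ and $P_v(0)=s_v$. Child $j$ receives the symbol $P_v(j)$.

These draws are made once and define the instance. A sample reveals the label of the child. It reveals the child's symbol only at stage $T$.

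**The decisions.** For $t\le T-1$, a decision consists of blocks $y_0,\dots,y_{d_t}\in\mathbb R^q$, with coordinates $y_{j,s}$. Its dimension is $O(A^2)$. Let $\{\mathbf e_s\}$ be the standard basis of $\mathbb R^q$, and define

$$\Phi_t(P)=\big(a\,\mathbf e_{P(0)},\;a_t\mathbf e_{P(1)},\dots,a_t\mathbf e_{P(d_t)}\big),\qquad X_t=\operatorname{conv}\{\Phi_t(P):\deg P\le k_t\}.$$

All the points $\Phi_t(P)$ have the same norm $R_t$, and $R_t^2=a^2+d_ta_t^2\le R^2$. Let $X_T=\{0\}$.

**The costs.** Put $\gamma=\Delta/a\le1$ and $\varsigma=a/(4T)$. Define

$$H(z)=\max_{\|p\|\le\gamma}\Big\{\langle p,z\rangle-\frac\varsigma{2\gamma}\|p\|^2\Big\},\qquad\psi_t(y)=\frac\mu2\big(\|y\|^2-R_t^2\big)+\iota_{X_t}(y).$$

Then $H(0)=0$ and $\psi_t(\Phi_t(P))=0$. For every coordinate $s$, we also have

$$H(z)\ge\gamma|z_s|-\frac\Delta{8T},\qquad\psi_t\ge-\frac\Delta{8T}.\tag{8}$$

The root cost is $f_o=\psi_1$. A node $v$ with label $j$ and stage $t$ has cost

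$$f_v(u,y)=\begin{cases}H(u_j-y_0)+\psi_t(y),&2\le t\le T-1,\\ \Delta-u_{j,s_v}+\iota_{\{0\}}(y),&t=T.\end{cases}$$

Only the costs of stage $T$ depend on the symbols.

**Lemma 5.3.** *Every such instance satisfies Assumption 1.*

*Proof.* Parts (a) and (b) hold by construction, since $R\le1/2$. At stage $T$, the value function is affine with a slope of norm 1.

For the other stages, note that $\nabla H$ is bounded by $\gamma$ and is $(\gamma/\varsigma)$-Lipschitz. Thus

$$H(z+h)-H(z)-\langle\nabla H(z),h\rangle\le\gamma\min\{2\|h\|,\|h\|^2/\varsigma\}\le2\gamma\varsigma^{-\nu}\|h\|^{1+\nu}.$$

The constant satisfies $2\gamma\varsigma^{-\nu}=8(4T)^\nu L/(8T)^{1+\nu}\le L$.

Fix $x$, and let $y$ attain the minimum defining $V_v(x)$. The differentiable function $f_v(\cdot,y)+Q_v(y)$ lies above the convex function $V_v$ and touches it at $x$. Its gradient at $x$ is therefore the only subgradient of $V_v$ there. Parts (c) and (d) follow from the two properties of $H$. ∎

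**Lemma 5.4.** *We have $\phi_*\le0$, and every $y\in X_1$ satisfies*

$$\phi(y)\ge\Delta\Big(1-\frac{y_{0,s_o}}a\Big)-\frac{3\Delta}8.$$

*Proof.* We prove two statements by backward induction, for a node $v$ with label $j$ and stage $t\ge2$, and for $u\in X_{t-1}$:

1. $V_v(u)\le0$ if $u_j=a_{t-1}\mathbf e_{s_v}$;
2. $V_v(u)\ge\Delta(1-u_{j,s_v}/a_{t-1})-3(T-t)\Delta/(8T)$.

Both hold at stage $T$, because $a_{T-1}=\Delta$. Let $2\le t\le T-1$, and recall that $a_{t-1}=a$. For statement 1, choose $y=\Phi_t(P_v)$. Then $f_v(u,y)=0$, and $Q_v(y)\le0$ by induction.

For statement 2, write $y=\sum_P\alpha_P\Phi_t(P)$ as a convex combination. Put $\pi=y_{0,s_v}/a$, which is the total weight of the polynomials with $P(0)=s_v$. Every other polynomial differs from $P_v$, so it agrees with $P_v$ at no more than $k_t$ points. Hence

$$\frac1{d_t}\sum_{i=1}^{d_t}\Big(1-\frac{y_{i,P_v(i)}}{a_t}\Big)\ge(1-\pi)\Big(1-\frac{k_t}{d_t}\Big)\ge1-\pi-\frac1{8T}.$$

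The induction hypothesis now gives

$$Q_v(y)\ge\Delta(1-\pi)-\frac\Delta{8T}-\frac{3(T-t-1)\Delta}{8T}.\tag{9}$$

By (8), $f_v(u,y)\ge\Delta(\pi-u_{j,s_v}/a)-2\Delta/(8T)$. Adding this to (9) and minimizing over $y$ proves statement 2.

At the root, the choice $y=\Phi_1(P_o)$ gives $\phi_*\le0$. Inequality (9) also holds there. Together with the bound on $\psi_1$ in (8), it gives the remaining claim. ∎

**Lemma 5.5.** *Let $\mathcal K_t=\prod_{i=t}^{T-1}(k_i+1)$, with $\mathcal K_T=1$. Fix a node $v$ of stage $t$ and a set of fewer than $\mathcal K_t$ leaves in its subtree. The symbols of these leaves are jointly independent of $s_v$.*

*Proof.* For $t=T$, the set is empty. For $t<T$, call a child of $v$ *heavy* if its subtree contains at least $\mathcal K_{t+1}$ of the chosen leaves. There are at most $k_t$ heavy children.

Given $P_v$, the subtrees of the children are independent, and each depends on $P_v$ only through that child's symbol. By induction, the chosen leaves below a child that is not heavy have a law that does not depend on this symbol.

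The symbols of the heavy children are values of $P_v$ at no more than $k_t$ distinct nonzero points. By polynomial interpolation, they are jointly uniform for each value of $P_v(0)$. Thus the law of all the chosen symbols does not depend on $s_v$. ∎

**Proof of Theorem 3.1.** Run the method on the random instance. Let $y$ be its output, which lies in $X_1$ almost surely. Let $\mathcal E$ be the event that it draws fewer than $\mathcal K_1$ samples.

Fix the random bits of the method and those that select the labels of the samples. The method is then a deterministic decision tree that queries leaf symbols. Each complete run belonging to $\mathcal E$ occurs exactly when a fixed set of fewer than $\mathcal K_1$ leaves carries prescribed symbols. By Lemma 5.5, that event is independent of $s_o$.

The run determines $y$, and the entries of $y_0/a$ sum to 1. Summing over these runs and averaging over the fixed bits gives

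$$\mathbb E\big[\mathbf 1_{\mathcal E}\,y_{0,s_o}/a\big]\le1/q\le1/8.$$

Lemmas 5.3 and 5.4 then imply

$$\frac\Delta4=\varepsilon\ge\mathbb E[\phi(y)-\phi_*]\ge\Delta\Big(1-\frac18-\mathbb P(\mathcal E^c)\Big)-\frac{3\Delta}8.$$

Therefore $\mathbb P(\mathcal E^c)\ge1/4$, and the expected number of samples is at least $\mathcal K_1/4$. Some fixed instance attains at least this average, and (7) gives the stated bound. ∎

**Remark.** The polytopes $X_t$ generally have very many vertices, but exponential growth in $T$ does not depend on this. Take $\mu=\nu=0$, $L=2$ and $\varepsilon=1/(64T^2)$, so that $d_t\ge16T$. Use $k_t=1$ and replace $H$ by $\gamma\|\cdot\|_\infty$. Assumption 1, (8) and Lemmas 5.4–5.5 still hold. Every stage is now a linear program of size polynomial in $T$, and at least $2^{T-3}$ samples are needed.

## 6 Concluding Remarks

For fixed $T$, Theorems 2.1 and 3.1 determine the exponent of $1/\varepsilon$ for every Hölder parameter, with or without strong convexity. The exponent grows linearly with $T$ unless the problem is both smooth and strongly convex. The upper bound rests on one use of the inexactness criterion of [3]: the same inequality makes the multipliers converge and supplies a lower model to the preceding stage.

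Several questions remain. In the smooth strongly convex case, the bounds differ by a factor $\log^{2(T-2)}(1/\varepsilon)$. In all cases, their dependence on $T$ differs by a factor $T^{O(T)}$. The hard instances have dimension growing with $1/\varepsilon$, and their last stage depends on the whole history. They do not settle the complexity in fixed dimension or under stagewise independence. Finally, we have not optimized the constants or tested the method numerically.

## Appendix A: Analysis of the Framework in Section 4

Fix $g\in\partial V(x)$, so that $\|g\|\le1$. We first analyze one step, with a deterministic incoming multiplier $\lambda$.

**Lemma A.1.** *Let $\rho\ge8M(\delta)$ and $\lambda^+=\lambda+\rho(x-\bar u)$. Suppose that $\mathbb E[V(\bar u)+\langle\lambda^+,u'-\bar u\rangle]\le V(u')+\delta$ for all $u'$. Put $z=\lambda-g$ and $z^+=\lambda^+-g$. Then*

$$V(x+h)\ge V(x)+\langle\mathbb E\lambda^+,h\rangle-\delta-\frac{\|z\|^2}{4\rho}\quad\text{for all }h,\tag{10}$$

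$$\mathbb E\|z^+\|^2\le\frac18\|z\|^2+2\rho\delta.\tag{11}$$

*Proof.* We have $V(\bar u)\ge V(x)+\langle g,\bar u-x\rangle$ and $x-\bar u=(z^+-z)/\rho$. The hypothesis with $u'=x+h$ therefore gives

$$V(x+h)+\delta\ge V(x)+\langle\mathbb E\lambda^+,h\rangle+\frac1\rho\mathbb E\langle z^+,z^+-z\rangle.\tag{12}$$

Since $\langle z^+,z^+-z\rangle\ge-\|z\|^2/4$, this proves (10).

For (11), we replace the Hölder bound by a quadratic one, as in [13]. Write $M=M(\delta)$. If $\|h\|\le(\delta/L)^{1/(1+\nu)}$, then $L\|h\|^{1+\nu}\le\delta$. Otherwise, $L\|h\|^{1+\nu}\le M\|h\|^2$. Assumption 1(d) thus yields

$$V(x+h)\le V(x)+\langle g,h\rangle+M\|h\|^2+\delta.$$

Let $\bar z=\mathbb Ez^+$. Insert this bound in (12) with the deterministic choice $h=\bar z/(2M)$. We obtain

$$\frac1\rho\big(\mathbb E\|z^+\|^2-\langle\bar z,z\rangle\big)+\frac{\|\bar z\|^2}{4M}\le2\delta.$$

Because $\rho\ge8M$, it follows that

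$$\mathbb E\|z^+\|^2\le\langle\bar z,z\rangle-2\|\bar z\|^2+2\rho\delta\le\frac18\|z\|^2+2\rho\delta.\qquad∎$$

**Proof of Theorem 4.1.** Let $E_l=\mathbb E\|\lambda_l-g\|^2$ and $w_l=w(\delta_l)$. Applying (11) conditionally at each step gives

$$E_l\le E_{l-1}/8+2\rho_l\delta_l.$$

We claim that $E_{l-1}\le44w_l$ for $1\le l\le J$. For $l=1$, this holds because $E_0\le1$ and $w_1\ge1/2$. If it holds at some $l<J$, then (5) and (3) give

$$E_l\le5.5w_l+16w_l\le22w_l\le44w_{l+1}.$$

This proves the claim. At the last step, the same recursion gives $E_J\le5.5w_J+16Tw_J\le22Tw_J$. Hence, for every $l$,

$$\mathbb E\|\lambda_l-\lambda_{l-1}\|^2\le2E_l+2E_{l-1}\le(44T+88)w_l\le88Tw_l,$$

which is (a).

For (b), apply (10) at step $J$ and take expectations. The total error is at most

$$\delta_J+\frac{E_{J-1}}{4\rho_J}\le\delta_J+\frac{44\,\delta_JM(\delta_J)}{32\,TM(\delta_J)}\le\kappa\delta_J.\qquad∎$$

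## Appendix B: Deferred Proof for the Inner Loop

**Proof of Lemma 5.1.** The argument follows the usual analysis of stochastic composite steps [4, 10], while keeping track of the multiplier.

Since $\sigma^2A(\eta)\ge1$, we have $K\le16\sigma^2A(\eta)\le16T^2\sigma^2A(\delta)$. Each oracle call draws at most $c$ samples in expectation, which proves the sample bound.

Drop the subscript $v$. We have $f(u,y)\ge V(u)-\max_{X_t}Q$, and $V$ is Lipschitz. Comparing $(u_k,y_k)$ with a fixed point of $\operatorname{dom}f$ in Step 1 therefore gives

$$\|u_k\|^2\le C(1+\|\lambda\|^2+\|g_k\|)$$

for a constant $C$ that does not depend on $\lambda$ or $g_k$. The same comparison bounds $f(u_k,y_k)$ from above. Hence $\bar u$ has a finite second moment, and all expectations below are finite.

Fix $u'$, and let $y'$ attain the minimum defining $V(u')$. Put $\zeta_k=\lambda+\rho(x-u_k)$. The optimality condition in Step 1 is

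$$\big(\zeta_k,\;-g_k-\tau_k(y_k-y_{k-1})\big)\in\partial f(u_k,y_k).$$

Assumption 1(a) then gives

$$\begin{aligned}f(u',y')\ge{}&f(u_k,y_k)+\langle\zeta_k,u'-u_k\rangle-\langle g_k,y'-y_k\rangle+\frac{\tau_k}2\|y_k-y_{k-1}\|^2\\&+\frac{\tau_k+\mu}2\|y'-y_k\|^2-\frac{\tau_k}2\|y'-y_{k-1}\|^2.\end{aligned}\tag{13}$$

The function $Q$ is 1-Lipschitz. Applying (4) conditionally on the past gives

$$Q(y')\ge\mathbb E\big[Q(y_k)-\|y_k-y_{k-1}\|+\langle g_k,y'-y_{k-1}\rangle\big]-\frac\delta\kappa.\tag{14}$$

Add (14) to the expectation of (13). The two terms containing $g_k$ combine to $\langle g_k,y_k-y_{k-1}\rangle$. Moreover,

$$\mathbb E\Big[\frac{\tau_k}2\|y_k-y_{k-1}\|^2-(1+\|g_k\|)\|y_k-y_{k-1}\|\Big]\ge-\frac{\mathbb E(1+\|g_k\|)^2}{2\tau_k}\ge-\frac{2\sigma^2}{\tau_k}.$$

Now multiply by $\omega_k$ and sum over $k$. Both parameter choices satisfy $\sum_k\omega_k=1$ and $\omega_k(\tau_k+\mu)\ge\omega_{k+1}\tau_{k+1}$, so the distance terms telescope. Using $\|y'-y_0\|\le1$, we obtain

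$$V(u')\ge\mathbb E\sum_k\omega_k\big[f(u_k,y_k)+Q(y_k)+\langle\zeta_k,u'-u_k\rangle\big]-\frac\delta\kappa-\mathcal R,$$

where

$$\mathcal R:=\frac{\omega_1\tau_1}2+\sum_k\frac{2\sigma^2\omega_k}{\tau_k}.$$

If $\mu\le\eta$, then $A(\eta)=\eta^{-2}$ and $\mathcal R=2\sigma/\sqrt K\le\eta$. Otherwise, $A(\eta)=1/(\mu\eta)$, and $\mu\le1\le\sigma$ gives

$$\mathcal R\le\frac2{K(K+5)}\Big(\frac{3\mu}2+\frac{6\sigma^2K}\mu\Big)\le\frac{15\sigma^2}{\mu K}\le\eta.$$

Since $T\ge2$, we have $\delta/\kappa+\eta\le\delta$.

The function $u\mapsto\langle\lambda+\rho(x-u),u'-u\rangle$ is convex, as are $f$ and $Q$. Jensen's inequality therefore gives

$$V(u')+\delta\ge\mathbb E\big[f(\bar u,\bar y)+Q(\bar y)+\langle\lambda^+,u'-\bar u\rangle\big].$$

The bound $f(\bar u,\bar y)+Q(\bar y)\ge V(\bar u)$ proves the claim at a non-root node. At the root, the same argument without $u$, with $y'$ a minimizer of $\phi$, gives $\mathbb E\phi(\bar y)\le\phi_*+\delta$. ∎
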